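\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Nbd}{\operatorname{Nbd}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The classification of doubly primitive knots in lens spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A knot on a genus two Heegaard surface is doubly primitive if it represents a primitive element in the fundamental group of each handlebody. Such knots have been classified in $S^3$ and in $S^1\times S^2$. We classify them in every lens space $L(p,q)$ with $p\geq 1$. Each is a Berge--Gabai knot, a knot on the fiber of a genus one fibered knot, the connected sum of a torus knot and a core, or a member of one of five explicit families. Equivalently, we determine all $(1,1)$-knots that have an integral surgery to such a lens space. The proof is combinatorial, and uses neither Floer homology nor lattice embeddings.
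\end{abstract}

\maketitle

\section{Introduction}

A knot lying on a genus-$2$ Heegaard surface is called {\it doubly primitive} if each of the two handlebodies contains a disk that meets it in a single point. Berge \cite{Be1} observed that surgery on such a knot along the surface framing yields a lens space. In fact, a framed knot is doubly primitive exactly when its surgery dual is a {\it $(1,1)$-knot}, that is, a knot in one-bridge position with respect to a Heegaard torus (see \cite[Lemma 3]{BDH}). Thus to classify the doubly primitive knots in a manifold is to find all $(1,1)$-knots that have an integral surgery to it.

For the $3$-sphere, Berge gave a list in three groups: knots in a solid torus with a solid torus surgery, knots on the fiber of a genus one fibered knot, and sporadic knots. Greene \cite{Gr} proved that the list is complete, as a consequence of his solution of the lens space realization problem. For $S^1\times S^2$, Baker, Buck and Lecuona \cite{BBL} conjectured an analogous list. After partial results of Cebanu \cite{Ce}, its completeness follows from recent work of Greene, Liang and Luecke \cite{GLL}, who also treat the connected sums of $S^1\times S^2$ with lens spaces. In all these manifolds, a tunnel number one knot with irreducible exterior and a lens space surgery is doubly primitive, by Li, Moriah and Pinsky \cite{LMP}.

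Less is known in the other lens spaces. Baker, Doleshal and Hoffman \cite{BDH} classified the non-hyperbolic knots with lens space surgeries and studied many hyperbolic ones. To our knowledge, however, no list of doubly primitive knots has been proved complete for any $L(p,q)$ with $p\geq2$. The classifications above rest on the fact that the dual knot is simple, and hence determined by its homology class. That fact comes from wave theorems for Heegaard diagrams which are not available for a general lens space.

The purpose of this paper is to classify the doubly primitive knots in all the lens spaces $L(p,q)$, $p\geq1$, at once (Theorem \ref{thm:main}). The first two of Berge's groups persist. They are joined by the connected sums found in \cite{BDH} and by five sporadic families, listed in Table \ref{table}. In particular, we obtain all the simple knots with an integral surgery to one of these lens spaces (Corollary \ref{cor:dual}). We also find that if $L(p,q)$ is not obtained by integral surgery on a linear chain of at most four unknots, then all its doubly primitive knots come from knots in solid tori (Corollary \ref{cor:long}). For $p=1$ the argument is independent of \cite{Gr}. We do not classify all surgeries between lens spaces, since there are such surgeries on knots of tunnel number two \cite{DHL}.

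The idea is to work in the lens space containing the knot, and to choose a primitive disk that meets the knot as few times as possible. Primitivity of the knot produces many other disks which meet it fewer times, and none of them is allowed to be primitive. This puts the knot in a normal form with six weights, which is an R-R diagram in the sense of \cite{OS, Be1}. Known restrictions on primitive words then determine the weights.

\smallskip

In what follows $L=L(p,q)$ with $p\geq 1$, so that $S^3$ is allowed and $S^1\times S^2$ is not. We write $(V,W;\Sigma)$ for a genus-$2$ Heegaard splitting of $L$, and $K\subset\Sigma$ for a simple closed curve, framed by $\Sigma$. Framed knots are considered up to homeomorphisms which may reverse orientation. A disk and its boundary are denoted by the same letter, and $i(\cdot,\cdot)$ is the geometric intersection number in $\Sigma$.

\section{Curves on the Heegaard surface}

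\subsection{Primitive words}

An element of a free group is {\it primitive} if it belongs to a basis. A simple closed curve on the boundary of a handlebody represents a primitive element if and only if it meets some disk once \cite{Go}.

\begin{lemma}\label{lem:words}
Let $\{A,B\}$ be a basis of the free group of rank two.
\begin{enumerate}
\item A cyclically reduced primitive word does not contain both a letter and its inverse.
\item If $AB^{h_1}\cdots AB^{h_m}$ is primitive and $m\geq2$, then the integers $h_i$ take exactly two values, and these are consecutive. In particular, a primitive positive word in $A$ and $B^k$, $k\geq2$, contains $A$ only once.
\item Let $\rho$ be a unit modulo $n$, and let $J\subset\Z/n$ be an interval of $u$ elements, $0<u<n$. Form the word of length $n$ whose $i$-th letter is $A$ if $i\rho\in J$, and $B$ otherwise. If it is primitive, then $u\equiv\pm1$ or $u\equiv\pm\rho\pmod n$.
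\end{enumerate}
\end{lemma}

Parts (1) and (2) are due to Cohen, Metzler and Zimmermann \cite{CMZ}; see also \cite{OZ}. (In (2), replacing $A$ by $AB^k$ makes all the exponents large.) Part (3) is \cite[Lemma 3.2]{CK}, where the parameter $q$ is the inverse of our $\rho$.

\begin{lemma}\label{lem:product}
Let $F\subset\Sigma$ be a once-holed torus such that $\pi_1(F)\to\pi_1(V)$ is an isomorphism. Then every non-separating curve in $F$ or in $\Sigma-F$ is primitive in $V$. If $\pi_1(F)\to\pi_1(W)$ is also an isomorphism, then $F$ is the fiber of a fibered knot in $L$.
\end{lemma}

\begin{proof}
We have $(V,F)\cong(F\times I,F\times\{0\})$ by \cite[Theorem 10.2]{He}, and both statements follow.
\end{proof}

Suppose that the strands of a simple closed curve all run in the same direction through a band, which splits into two non-empty bands that merge again into the first. We call such a curve a {\it two-band curve}. The union $F$ of the bands is a once-holed torus, since otherwise the curve would be disconnected. The two {\it circuits} through the bands form a basis of $\pi_1(F)$. The curve is a positive word in them, and the number of occurrences of each is the number of strands in its band.

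\subsection{Dual pairs}

A {\it dual pair} consists of disks $D\subset V$ and $E\subset W$ that meet in one point, and a disk that belongs to a dual pair is called {\it primitive}. Dual pairs exist by \cite{Wa, BO}. Given one, put $T=\Nbd(D\cup E)\subset\Sigma$, and let $T'$ be the complementary once-holed torus. There are disks $D_0\subset V$ and $E_0\subset W$ with non-separating boundaries in $T'$, and $i(D_0,E_0)=p$. Let $x,y\in\pi_1(V)$ be the generators dual to $D,D_0$, and let $X,Y\in\pi_1(W)$ be dual to $E,E_0$.

Arrange that $K$ meets $\partial T$ minimally. If they meet, then $K$ is cut into essential {\it $T$-arcs} and {\it $T'$-arcs}. An oriented $T$-arc has algebraic intersection numbers $a$ with $D$ and $c$ with $E$. It reads $x^a$ in $\pi_1(V)$ and $X^c$ in $\pi_1(W)$. An oriented $T'$-arc has a {\it class} $t\in H_1(T',\partial T')\cong\Z^2$, and reads $y^{b(t)}$ and $Y^{d(t)}$. Here
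\[ b,d\colon H_1(T',\partial T')\to\Z \]
are the epimorphisms given by intersection with $D_0$ and $E_0$.

Disjoint essential arcs in a once-holed torus fall into at most three parallel families, and the classes of two different families form a basis. The endpoints of each family form two antipodal blocks on the boundary. If there are three families, then the arcs starting in three consecutive blocks have classes of the form $t$, $t+s$, $s$.

\subsection{Folds}\label{sec:folds}

Suppose that $K$ has $n\geq1$ $T$-arcs, and that all of them satisfy $|a|,|c|\leq1$. Orient $D$ and $E$ suitably, and number the points of $K\cap\partial T$ in cyclic order as $1,\dots,n,1',\dots,n'$, so that the following holds. The set $\{1,\dots,n\}$ is the union of consecutive, possibly empty, intervals $I_1,I_2,I_3$ of sizes $w_1,w_2,w_3$. The $T$-arc starting at $i\in I_k$ ends at $\varphi(i)'$, where $\varphi$ reflects each $I_k$, and it has
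\[ (a,c)=(0,1),\ (1,1),\ (1,0)\qquad\text{for } k=1,2,3. \]
We call the intervals $I_k$ the {\it upper folds}.

Identify $i$ with $i'$. Each family of $T'$-arcs then occupies an interval of $\Z/n$, called a {\it lower fold}, and its arcs join points that are symmetric about the {\it center} of this interval. A $T'$-arc is {\it reversing} if it joins two primed or two unprimed points. This happens when the part of its fold between its ends contains the gap between $n$ and $1$, which we denote by $\frac12$. The {\it class} of a lower fold is the class of its non-reversing arcs, oriented from primed to unprimed points. If the center is $\frac12$, we use the arc starting at $1'$ instead. When there are three lower folds and we order them by their centers in $[\frac12,n]$, the middle class is the sum of the other two.

If $w_2=0$, we may reverse the orientation of $D$ and number the points in the opposite direction. This exchanges the gaps $\frac12$ and $w_1+\frac12$.

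Now suppose that there is no reversing arc. Then $K$ is described by two partitions of the interval $\{1,\dots,n\}$ into folds. It passes alternately through upper and lower folds, and each fold is a band that reflects its interval. We will use the following form of Rauzy induction \cite{Ra}. Let $G$ and $G'$ be the folds of the two partitions at one end of the interval, with $|G|\leq|G'|$. Since $K$ is connected, equality holds only if $n=1$. Otherwise put
\[ h=|G'|-|G|,\qquad |G|=kh+e,\quad 0\leq e<h. \]
A strand entering $G'$ at one of the $h$ points outside $G$ comes back to these points after running through $G'(GG')^k$ or $G'(GG')^{k+1}$, because each round moves it by $h$. The second case occurs for $e$ of the points. Thus we can delete the points of $G$, and replace $G'$ by one new fold if $e=0$ and by two new folds if $e>0$. We say that $G$ is {\it absorbed} in $G'$. If at some stage one partition has a single fold and the other has two, then $K$ is a two-band curve.

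We also need one computation of return times.

\begin{lemma}\label{lem:return}
Let $m\geq2$, and let $N>m+1$ be prime to $m+1$. Consider the first returns of the rotation $i\mapsto i+m+1$ of $\Z/N$ to $\{N-m+1,\dots,N\}$. Exactly one of the $m$ returning orbits passes through $1$. Either two of the others have lengths that differ by one, or they all have the same length $j$. The latter holds if and only if $N=j(m+1)+\eps$ with $\eps=\pm1$, and then the orbit through $1$ has length $2j+\eps$.
\end{lemma}

\begin{proof}
Write $N=k(m+1)+e$ with $1\leq e\leq m$. After one step the orbits are at $2,\dots,m+1$. The $e-1$ orbits at $2,\dots,e$ have length $k+1$, and the $m-e$ orbits at $e+2,\dots,m+1$ have length $k$. The one at $e+1$ reaches $N+1\equiv1$ at step $k+1$, and returns $k$ steps later.
\end{proof}

\section{Minimal dual pairs}

From now on $K$ is primitive in both $V$ and $W$.

\subsection{The standard knots}

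We call a framed knot in $L$ {\it standard} if it is of one of the following types.
\begin{enumerate}
\item[(I)] A {\it Berge--Gabai knot}: a knot in a solid torus of the genus one splitting, whose framed surgery turns this solid torus into a solid torus.
\item[(II)] A non-separating curve on the fiber of a genus one fibered knot, framed by the fiber.
\item[(III)] A curve on $\Sigma$ which, for some dual pair, has a single $T'$-arc, and this arc has $|b|=|d|=1$. This is the connected sum of a torus knot in $S^3$ and a core of $L(p,1)$.
\end{enumerate}
The knots in solid tori that occur in (I) are classified in \cite{Be2, Ga}, and the fibered knots that occur in (II) are classified in \cite{Ba}.

\begin{lemma}\label{lem:BG}
If $i(K,D)\leq1$ for some primitive disk $D$, then $K$ is of type {\rm (I)}.
\end{lemma}

\begin{proof}
Say $D\subset V$. The solid torus $U=W\cup\Nbd(D)$ and its exterior form a genus one splitting of $L$. If $K$ misses $D$, then it is isotopic to the core of the exterior, since it is primitive in $V$.

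Suppose that $K$ meets $D$ once. Push $\Sigma$ slightly into $W$. It divides $U$ into a copy of $W$ and a thickened torus with a $1$-handle, whose cocore is $D$. The surgery amounts to attaching a $2$-handle along $K$ to each piece and gluing the results. The first piece becomes a solid torus and the second a thickened torus.
\end{proof}

\subsection{Arcs and their heights}

Let $(D,E)$ be a dual pair such that $K$ meets $D$. Cutting $\Sigma$ along $D$ gives a torus with two holes $D^+$ and $D^-$, which lies on the boundary of a solid torus with meridian $D_0$. The curve $K$ is cut into {\it $D$-arcs}. A $D$-arc is {\it spanning} if it joins the two holes, in which case we orient it from $D^+$ to $D^-$. Otherwise it is a {\it loop}. The {\it length} of a $D$-arc is the number of $T'$-arcs in it, its {\it class} is the sum of their classes, and its {\it height} is the value of $b$ on its class. A spanning arc of length one is called {\it short}.

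The curve $E$ becomes an arc from $D^+$ to $D^-$. After we slide its ends around the holes, a $D$-arc of length $k\geq1$ crosses it $k-1$ times. We define {\it $E$-arcs} symmetrically, with heights given by $d$. Everything in this subsection applies to them as well.

\begin{lemma}\label{lem:heights}
A loop, closed up through its hole, is a meridian of the solid torus. The heights of two spanning $D$-arcs differ by at most one. If there is no loop and $i(K,D)\geq2$, then the heights are not all equal.
\end{lemma}

\begin{proof}
If there is no loop, this is Lemma \ref{lem:words}(2). Suppose that there is one. The two holes carry equally many endpoints, so there are loops at both. A loop that is inessential in the closed torus would enclose the other hole, and a loop at that hole would then form a bigon with $D$. Hence all loops are essential, and they are all parallel in the closed torus.

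If their height were not zero, the word of $K$ would be cyclically reduced and would contain both $x$ and $x^{-1}$. So they are meridians. Two of them, one at each hole, cut the torus into two annuli. Spanning arcs in the same annulus have the same height, and those in different annuli have heights that differ by one.
\end{proof}

Each $D$-arc $\sigma$ gives disks of $V$ that meet $K$ fewer times than $D$ does. If $\sigma$ is a loop, consider the two {\it push-offs} of $\sigma$, which are the components of the frontier of a neighborhood of $\sigma$ and its hole. They bound non-separating disks, and together they meet $K$ in $i(K,D)-2$ points. If $\sigma$ has length $k$, then one of them meets $E$ in $k-1$ points and the other in $k$ points.

If $\sigma$ is spanning, let $D_\sigma$ be the meridian that lies in the once-holed torus $\Sigma-\Nbd(D\cup\sigma)$. In this torus the class of another spanning arc is the difference between its class and that of $\sigma$, and geometric and algebraic intersection numbers with $D_\sigma$ agree up to sign. So $D_\sigma$ meets once each spanning arc whose height differs from that of $\sigma$, and it misses all other $D$-arcs. If $\sigma$ is short and has class $t$, then for the same reason $D_\sigma$ meets $E$ in $|b(t)|$ points.

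\subsection{Consequences of minimality}\label{sec:minimal}

Assume that $K$ is not standard. Let $m$ be the least intersection number of $K$ with a primitive disk in $V$ or $W$. Exchanging $V$ and $W$ if necessary, choose a primitive disk $D\subset V$ with $i(K,D)=m$. Among the disks dual to $D$, choose $E$ so that $m'=i(K,E)$ is least. By Lemma \ref{lem:BG},
\[ 2\leq m\leq m'. \]
In particular $K$ meets $\partial T$. We keep this pair until the end of Section \ref{sec:cases}.

\begin{lemma}\label{lem:minimal}
The following hold.
\begin{enumerate}
\item Every loop, whether a $D$-arc or an $E$-arc, has length at least three.
\item If $t$ is the class of a short $D$-arc or a short $E$-arc, then $|d(t)|\neq1$.
\item If a short $E$-arc has class $t$ with $|b(t)|=1$, then at least $m$ spanning $E$-arcs have height different from $d(t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A loop has positive length. If it is a $D$-arc of length one or two, then one of its push-offs meets $E$ once, contrary to the choice of $D$. If it is an $E$-arc, then one of its push-offs meets $D$ once, contrary to the choice of $E$.

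(2) Let $\sigma$ be a short arc of class $t$ with $|d(t)|=1$. If $\sigma$ is an $E$-arc, then $E_\sigma$ is dual to $D$, contrary to the choice of $E$. If $\sigma$ is a $D$-arc, put $F=\Nbd(D\cup\sigma)$. A basis of $\pi_1(F)$ maps to $X^{\pm1}$ and $X^kY^{\pm1}X^l$ in $\pi_1(W)$, for some $k$ and $l$. By Lemma \ref{lem:product}, the disk $D_\sigma$ is primitive, contrary to the choice of $D$.

(3) The last argument, with $V$ and $W$ exchanged, shows that $E_\sigma$ is primitive. Hence $i(K,E_\sigma)\geq m$.
\end{proof}

\begin{lemma}\label{lem:heavy}
If more than $m'-m$ of the $E$-arcs are short, parallel and of class $t$, then $|b(t)|\geq2$.
\end{lemma}

\begin{proof}
We have $|b(t)|\neq1$ by Lemma \ref{lem:minimal}(3). Suppose that $b(t)=0$, so that one of these arcs $\sigma$ is disjoint from $D_0$. The curve $E$ is a longitude of the solid torus obtained by cutting $V$ along $D_0$. Closing up $\sigma$ with a suitable number of turns along $E$, we obtain a meridian $D_*$ of this solid torus which meets $E$ once.

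For the rest of this proof, $T,T',a,b,c,d$ refer to the dual pair $(D_*,E)$. We take $T=\Nbd(E\cup\sigma)$ to contain all the $E$-arcs parallel to $\sigma$. By Lemma \ref{lem:heights} there are other $E$-arcs, and each of them contains a single essential $T'$-arc. Their number $k$ is less than $m$.

Every $T$-arc has $c\neq0$. Since $\sigma$ now has height zero, every $T'$-arc has $|d|\leq1$. Since $i(K,D_*)\geq m>k$, some $T$-arc has $|a|\geq2$, and so none has $a=0$. Thus every $D_*$-arc has length at most one, and one of them has length zero. It follows that every $T'$-arc has $|b|\leq1$ as well.

If $p=1$, then $D_0$ is a primitive disk with $i(K,D_0)\leq k<m$, which is impossible. So $p\geq2$. An arc with $b=0$ or $d=0$ would have the other number equal to $\pm p$. Hence every $T'$-arc has $|b|=|d|=1$. If $k=1$, then $K$ is of type (III).

Suppose that $k\geq2$. Both words of $K$ are cyclically reduced, so by Lemma \ref{lem:words}(1) we may assume that $a,b,c,d$ are all positive along $K$. The $T'$-arcs are then parallel and coherently oriented. By Lemma \ref{lem:words}(2), each of $a$ and $c$ takes exactly two consecutive values. If there were three families of $T$-arcs, both $a$ and $c$ would take the values $1,2,1$ on them, and the outer two would have the same class. Hence there are two families, and $K$ is a two-band curve. Its circuits read $x^ay$ and $x^{a+1}y$ in $\pi_1(V)$, and $X^cY$ and $X^{c\pm1}Y$ in $\pi_1(W)$. By Lemma \ref{lem:product}, $K$ is of type (II).

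In both cases $K$ is standard, a contradiction.
\end{proof}

\begin{lemma}\label{lem:small}
Every $T$-arc has $|a|,|c|\leq1$.
\end{lemma}

\begin{proof}
If some $T$-arc has $|c|\geq2$, then none has $c=0$. So all $E$-arcs have length at most one, and one of them has length zero. By Lemmas \ref{lem:heights} and \ref{lem:minimal}(1),(2), they are all spanning and of height zero. This contradicts the last statement of Lemma \ref{lem:heights}. If some $T$-arc has $|a|\geq2$, then all of them have $|a|\geq1\geq|c|$, and so $m>m'$, again a contradiction.
\end{proof}

Thus Section \ref{sec:folds} applies, with
\[ m=w_2+w_3,\qquad m'=w_1+w_2,\qquad w_3\leq w_1. \]
A reversing arc with both ends in $I_1\cup I_2$, or both in $I_2\cup I_3$, would give a loop of length one. Hence {\it every reversing arc joins $I_1$ to $I_3$}.

Call a lower fold an {\it $E$-fold} if it contains a short $E$-arc, that is, if its center lies in $[1,m']$. Call it a {\it $D$-fold} if it contains a short $D$-arc, that is, if its center lies in $[w_1+1,n]$. Any other lower fold is {\it neutral}. The center of a neutral fold is $\frac12$, or it is $w_1+\frac12$ and $w_2=0$. By Lemma \ref{lem:minimal}(2), we have $|d|\neq1$ on the class of every fold that is not neutral. Since $d$ is onto, it follows that
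\begin{equation}\label{eq:zero}
\text{if $d$ vanishes on a lower fold, then all the others are neutral.}
\end{equation}

The {\it inner arcs} of a loop are its $T'$-arcs other than the first and the last. They have both ends in $I_3$ if the loop is an $E$-arc, and both ends in $I_1$ if it is a $D$-arc.

\begin{lemma}\label{lem:loop}
Suppose that the inner arcs of a loop all belong to one lower fold, of class $t$. Then $|d(t)|=1$ if the loop is an $E$-arc, and $|b(t)|=1$ if it is a $D$-arc.
\end{lemma}

\begin{proof}
We treat an $E$-arc, the other case being symmetric. The loop crosses the arc $D$ at $j\geq2$ points, which we number in order along $D$. The inner arcs are not reversing, so all these crossings have the same direction. An inner arc from the $k$-th point to the $l$-th, closed up along $D$, has algebraic intersection number $l-k$ with the loop, up to a fixed sign. Since the loop is homologous to $\pm E_0$, the number $l-k$ is constant and equal to $\pm d(t)$. So $\{1,\dots,j\}$ is an arithmetic progression with this difference.
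\end{proof}

\section{The classification}

\subsection{The sporadic knots}

Let $w=(w_1,w_2,w_3)$ and $v=(v_1,v_2,v_3)$ be triples of non-negative integers with the same sum. They determine a system of curves on $T\cup T'$ without reversing arcs. Its upper folds have sizes $w$, and its lower folds, from left to right, have sizes $v$ and classes $t$, $t+s$, $s$. Two epimorphisms $b,d\colon\Z t\oplus\Z s\to\Z$ determine $D_0$ and $E_0$. Hence they determine a Heegaard splitting of a lens space with $p=|\Delta|$, where
\[ \Delta=b(s)d(t)-b(t)d(s). \]
We call a framed knot {\it sporadic} if it arises in this way, with $\Delta\neq0$, from a row of Table \ref{table}. The rows may overlap with each other and with the standard types.

\begin{table}[ht]
\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{clll}
\hline
 & weights & parameters & conditions on $b$ and $d$\\ \hline
S1 & $w=((j-1)h,\ h+\eps,\ k-\eps)$ & $j\geq2$ & $|b(s-jt)|=1$\\
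 & $v=(jh,\ 0,\ k)$ & $\min(h,k)=1$ & $|d(t-\eps ks)|=1$\\ \hline
S2 & $w=(j+1,\ 0,\ k+1)$ & & $|b(s+(j+2)t)|=1$\\
 & $v=(j,\ 2,\ k)$ & & $|d(t+(k+2)s)|=1$\\ \hline
S3 & $w=(N-m,\ m,\ 0)$ & $N=j(m+1)+\eps$ & $|b(t+(j-1+\eps)s)|=1$\\
 & $v=(1,\ 0,\ N-1)$ & $N>m+1$ & $|d(t-s)|=1$\\ \hline
S4 & $w=(N-1,\ 0,\ m)$ & $N=j(m+1)+\eps$ & $|b(s+(j-1+\eps)t)|=1$\\
 & $v=(N-m-2,\ 1,\ 2m)$ & $N>m+2$ & $d(t)=2,\ d(s)=1$\\ \hline
S5 & $w=(N-1,\ 0,\ m)$ & $\gcd(N,m+1)=1$ & $b(t)=0,\ |b(s)|=1$\\
 & $v=(N-m-2,\ 1,\ 2m)$ & $N>m+2$ & $d(t)=2,\ d(s)=1$\\ \hline
\end{tabular}
\medskip
\caption{The sporadic knots. Here $h,j,k\geq1$, $m\geq2$ and $\eps=\pm1$.}
\label{table}
\end{table}

\subsection{Determination of the weights}\label{sec:cases}

We continue with the non-standard knot $K$ and the pair $(D,E)$ of Section \ref{sec:minimal}. The next three lemmas cover all possibilities.

\begin{lemma}\label{lem:case1}
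If $w_3=0$, then $K$ belongs to {\rm S1} or {\rm S3}.
\end{lemma}

\begin{proof}
There is no reversing arc, and every lower fold is an $E$-fold. By Lemma \ref{lem:heights}, $d$ takes exactly two consecutive values on these folds, and neither is $\pm1$. Such a value cannot be the sum of two others. So there are exactly two lower folds, of sizes $v_1,v_3$ and classes $t,s$, and $|d(t-s)|=1$. Thus $A=XY^{d(s)}$ and $B=XY^{d(t)}$ form a basis of $\pi_1(W)$.

If $w_1=0$, then $K$ is a two-band curve. Its circuits read $xy^{b(t)}$ and $xy^{b(s)}$ in $\pi_1(V)$, and these form a basis by Lemma \ref{lem:heights}. Then $K$ is of type (II), which is excluded. So $0<m<n$.

An upper fold followed by a lower fold acts on $\Z/n$ as the rotation by $\rho=v_1-w_1=m-v_3$. This is a unit because $K$ is connected. By Lemma \ref{lem:words}(3), one of the following four cases occurs.

\smallskip
\noindent{\it Case 1: $v_3=1$.} We have $|b(t)|\geq2$ by Lemma \ref{lem:heavy}. Absorb $I_1$ in the left lower fold. The new strands are $D$-arcs, and two new folds would have classes that differ by $t$. By Lemma \ref{lem:heights} there is only one. So $w_1=(j-1)h$ and $v_1=jh$, where $h=m-1$ and $j\geq2$. The $D$-arcs have classes $jt$ and $s$, whence $|b(s-jt)|=1$. This is S1 with $k=\eps=1$.

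\smallskip
\noindent{\it Case 2: $v_1=1$.} We have $|b(s)|\geq2$ by Lemma \ref{lem:heavy}, and $\rho\equiv m+1$. The $D$-arcs are the returning orbits of Lemma \ref{lem:return} with $N=n$. Each step contributes $s$ to the class, except that the step arriving at $1$ contributes $t$. No two classes can differ by $s$, so $N=j(m+1)+\eps$. Then $m-1$ of the $D$-arcs have class $js$, and one has class $t+(2j-1+\eps)s$. By Lemma \ref{lem:heights} we obtain S3.

\smallskip
\noindent{\it Case 3: $v_1,v_3\geq2$ and $m=2v_3$.} Here $\rho=v_3$, so $v_1$ and $v_3$ are coprime. Lemma \ref{lem:heavy} gives $|b(t)|\geq2$. As in Case 1, absorbing $I_1$ must give a single fold. Hence $v_1-w_1=v_3$ divides $v_1$, a contradiction.

\smallskip
\noindent{\it Case 4: $m=2v_3-n$.} Here $w_1=2v_1$ and $v_3=m+v_1$. Absorbing the left lower fold in $I_1$ gives one upper fold of size $v_1$. Absorb this in the remaining lower fold. Only the upper fold $I_2$ is left, and $m\geq2$, so there are two new lower folds and $K$ is a two-band curve. In $\pi_1(W)$ its circuits read $(AB)^kA$ and $(AB)^{k+1}A$ for some $k$, and these form a basis. In $\pi_1(V)$ each reads $x$ followed by a power of $y$, and they form a basis by Lemma \ref{lem:heights}. So $K$ is of type (II), a contradiction.
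\end{proof}

\begin{lemma}\label{lem:case2}
If $w_3>0$ and some $D$-fold is not an $E$-fold, then $K$ belongs to {\rm S1} or {\rm S2}, possibly after $V$ and $W$ are exchanged.
\end{lemma}

\begin{proof}
Let $s$ be the class of such a fold. Its center lies in $(m',n]$, so either some $T'$-arc has both ends in $I_3$, or $w_2>0$. In both cases fewer than $m$ of the $E$-arcs pass through $I_3$. The others, more than $m'-m$ in number, are short.

Suppose that there were two $E$-folds. Then $s$ is the difference of their classes, so $|d(s)|\leq1$. This contradicts Lemma \ref{lem:minimal}(2) and \eqref{eq:zero}. Thus there is exactly one $E$-fold, say of class $t$. By Lemma \ref{lem:heavy}, Lemma \ref{lem:minimal}(2) and \eqref{eq:zero}, we have $|b(t)|\geq2$ and $|d(s)|\geq2$. Hence
\begin{equation}\label{eq:exact}
\begin{gathered}
\text{no two spanning $D$-arcs have classes that differ by $t$,}\\
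\text{and no two spanning $E$-arcs have classes that differ by $s$.}
\end{gathered}
\end{equation}
In particular a third lower fold, if there is one, is neutral.

The inner arcs of a loop therefore all belong to the fold of class $t$ if it is a $D$-arc, and to the fold of class $s$ if it is an $E$-arc. By Lemma \ref{lem:loop} there are no loops. So $K$ crosses each of $D$ and $E$ in a single direction. Reversing the orientation of $D$ if necessary when $w_2=0$, we may assume that there is no reversing arc. Let $J_1$ and $J_3$ be the leftmost and rightmost lower folds. They have classes $t$ and $s$, and we denote their sizes by $v_1$ and $v_3$.

\smallskip
\noindent{\it Case 1: there are three lower folds.} The middle one is neutral, so $w_2=0$, and it joins the last $h$ points of $I_1$ to the first $h$ points of $I_3$ for some $h\geq1$. Absorb $J_1$ in $I_1$ and $J_3$ in $I_3$. A new strand on the left, extended through the middle fold at both ends, is a $D$-arc. A new strand on the right extends in the same way to an $E$-arc. By \eqref{eq:exact} each absorption gives a single fold, so $v_1=jh$ and $v_3=kh$ for some $j,k\geq1$.

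We are left with two upper folds of size $h$ and one lower fold of size $2h$. This is connected only if $h=1$. The $D$-arcs have classes $s$ and $2s+(j+2)t$, and the $E$-arcs have classes $t$ and $2t+(k+2)s$. By Lemma \ref{lem:heights} we obtain S2.

\smallskip
It remains to treat two lower folds. We have $v_1\neq w_1$ and $v_3\neq w_3$, and at least one of $v_1>w_1$ and $v_3>w_3$ holds. The rest of the proof does not use minimality, and the facts established above are symmetric under exchanging $V$ with $W$ and reversing the interval. So we may assume that $v_1>w_1$.

Absorb $I_1$ in $J_1$. By \eqref{eq:exact} there is a single new fold, so $w_1=(j-1)h$ and $v_1=jh$ with $j\geq2$ and $h\geq1$. The $D$-arcs have classes $jt$ and $s$. Hence $|b(s-jt)|=1$, and $P=xy^{jb(t)}$ and $S=xy^{b(s)}$ form a basis of $\pi_1(V)$.

\smallskip
\noindent{\it Case 2: $v_3>w_3$.} In the same way $w_3=(k-1)u$ and $v_3=ku$ with $k\geq2$, and $|d(t-ks)|=1$. After both absorptions $K$ is a two-band curve. It reads as a word with $h$ copies of $P$ and $u$ copies of $S^k$. Lemma \ref{lem:words}(2) gives $h=1$, and symmetrically $u=1$. This is S1 with $h=\eps=1$.

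\smallskip
\noindent{\it Case 3: $v_3<w_3$.} Put $u=w_3-v_3$, so that $h=w_2+u$, and absorb $J_3$ in $I_3$. The new upper folds occupy the last $u$ points of $J_1$. These are joined by $J_1$ to points of $I_1$, since $u\leq h\leq w_1$. So each new strand extends to an $E$-arc by one arc of class $t$ at each end. By \eqref{eq:exact} there is a single new fold, and $v_3=ku$ with $k\geq1$. The $E$-arcs have classes $t$ and $2t+ks$, whence $|d(t+ks)|=1$.

If $w_2=0$, then $u=1$ because $K$ is connected. If $w_2>0$, then $K$ is a two-band curve. With $A=XY^{d(t)}$ and $B=Y^{d(t+ks)}A^{j-1}$, it reads as a word with $w_2$ copies of $A^j$ and $u$ copies of $B$. Since $\{A,B\}$ is a basis, Lemma \ref{lem:words}(2) again gives $u=1$. Now $K$ reads $P^hS^k$ in $\pi_1(V)$, so $\min(h,k)=1$. This is S1 with $\eps=-1$.
\end{proof}

\begin{lemma}\label{lem:case3}
If $w_3>0$ and every $D$-fold is an $E$-fold, then $K$ belongs to {\rm S4} or {\rm S5}.
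\end{lemma}

\begin{proof}
No lower fold has its center in $[m'+1,n]$, so no $T'$-arc has both ends in $I_3$. Thus every $E$-arc has length at most two, and none is a loop.

\smallskip
\noindent{\sc Claim.} The interval $I_3$ is half of a neutral fold $J$.

\smallskip
\noindent{\it Proof of Claim.} Suppose that a lower fold ends at $i$ and one begins at $i+1$, where $i,i+1\in I_3$. The first has its center before $m'+1$, and its arcs at $m'+1$ are not reversing, since a reversing arc has its smaller end in $I_1$. The second has its center beyond $n$, so its arcs at $n$ are reversing. Since $\varphi(m'+1)=n$, this gives an $E$-arc that is a loop, a contradiction. Hence $I_3$ lies in a single lower fold $J$, on one side of its center.

Let $s$ be the class of $J$. The $E$-arcs through $I_3$ have class $2s$. If $J$ were an $E$-fold, then Lemmas \ref{lem:heights} and \ref{lem:minimal}(2) would give $d(s)=0$. Every neutral fold meets $I_3$, so by \eqref{eq:zero} there would be no other lower fold. All $E$-arcs would then have height zero, contrary to Lemma \ref{lem:heights}. So $J$ is neutral. Each of its arcs has an end in $I_3$, and the claim follows.

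\smallskip
All the other lower folds are $E$-folds. There is at least one, since otherwise $w_2=0$ and $w_1=w_3$, and connectedness gives $m=1$. If there are two, their classes differ by $s$, and $|d(s)|=1$ by Lemma \ref{lem:heights} and \eqref{eq:zero}.

\smallskip
\noindent{\it Case 1: $w_2>0$.} The center of $J$ is $\frac12$. Let $J'$ be the next lower fold, and let $J''$ be the one after it, if there is one. The curve $K$ crosses $D$ in opposite directions along $I_2$ and $I_3$. Orient $K$ so that it passes $I_1\cup I_2$ from unprimed to primed points, and take a $D$-arc $\sigma$ that runs from $I_3$ to $I_2$. It is a loop. Its first $T'$-arc has class $s$, and the others belong to $J'$ or $J''$.

Suppose that the last $T'$-arc of $\sigma$ belongs to $J'$. Then $J'$ meets $I_2$, so $J''$ is a proper, possibly empty, subset of $I_2$. The inner arcs of $\sigma$ all belong to $J'$, so $|b|=1$ on $J'$ by Lemma \ref{lem:loop}. But only $|J''|+w_3<m$ of the $E$-arcs lie outside $J'$. This contradicts Lemma \ref{lem:minimal}(3).

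Suppose that the last $T'$-arc belongs to $J''$. Let $t$ be the class of $J''$, so that $J'$ has class $t+s$. Let $D_*$ be the push-off of $\sigma$ that meets $E$ fewer times. Its $T$-arcs, of which there are at least two, are parallel to those of $I_1$ and coherently oriented. Its $T'$-arcs are the inner arcs of $\sigma$ and one more arc of class $t+s$, formed from the last and the first. Thus $D_*$ is a two-band curve whose circuits read $XY^{d(t)}$ and $XY^{d(t+s)}$. These form a basis of $\pi_1(W)$. By Lemma \ref{lem:product}, $D_*$ is a primitive disk, contrary to the choice of $D$.

\smallskip
So $w_2=0$ and $w_3=m$, and we may assume that the center of $J$ is $w_1+\frac12$. There is then no reversing arc. Absorb $I_3$ in $J$. This leaves the single upper fold $I_1$, and replaces $J$ by a lower fold $R$ of size $m$. The strands of $R$ read $y^{b(s)}xy^{b(s)}$ and $Y^{2d(s)}$.

\smallskip
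\noindent{\it Case 2: there is one other lower fold.} Let $t$ be its class. Then $K$ is a two-band curve. Its circuits read $XY^{d(t)}$ and $XY^{2d(s)}$, which form a basis by Lemma \ref{lem:heights}. The heights of the $D$-arcs are congruent modulo $b(t)$, so the same lemma gives $|b(t)|=1$. Hence the circuits form a basis of $\pi_1(V)$ as well. So $K$ is of type (II), a contradiction.

\smallskip
\noindent{\it Case 3: there are two other lower folds.} Call them $J_1$ and $J_2$, with sizes $v_1,v_2$ and classes $t,t+s$. Orient $E_0$ so that $d(s)=1$. The $E$-arcs have heights $d(t)$, $d(t)+1$ and $2$. Since $d(t)\neq1$, we get $d(t)=2$.

A lower fold followed by the upper fold translates $J_1$, $J_2$ and $R$ by $v_2+m$, $m-v_1$ and $-v_1-v_2$, respectively. This is the first return map to $\{1,\dots,m'\}$ of the rotation by $\rho=v_2+m$ of $\Z/N$, where $N=m'+v_2$. The orbit visits one of the $v_2$ extra points immediately after each point of $J_2$. Hence the word of $K$ in $\pi_1(W)$ is obtained by reading $XY^2$ at each of $1,\dots,m'$ and $Y$ at each extra point. Since $v_2<\rho$ and $v_2+\rho<N$, Lemma \ref{lem:words}(3) gives $v_2=1$. Thus the weights are those of S4 and S5, and $N$ is prime to $m+1$.

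Shift $\Z/N$ by one, so that the extra point is $1$ and $R=\{N-m+1,\dots,N\}$. The $D$-arcs correspond to the returning orbits of Lemma \ref{lem:return}. An orbit of length $l$ gives the class $2s+(l-1)t$, or $3s+(l-2)t$ if it passes through $1$. If the orbits that miss $1$ all have the same length, we obtain S4. Otherwise $|b(t)|\leq1$. Only one $E$-arc has height different from $d(t)$, so $b(t)=0$ by Lemma \ref{lem:minimal}(3), and we obtain S5.
\end{proof}

\subsection{The main theorem and its consequences}

\begin{theorem}\label{thm:main}
A framed knot in a lens space $L(p,q)$, $p\geq1$, is doubly primitive if and only if it is one of the following:
\begin{enumerate}
\item[(I)] a Berge--Gabai knot, with the framing of a solid torus surgery;
\item[(II)] a non-separating curve on the fiber of a genus one fibered knot, framed by the fiber;
\item[(III)] the connected sum of a torus knot in $S^3$ and a curve on the Heegaard torus of $L(p,1)$ that is a longitude of both solid tori, each framed by its torus;
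\item[(IV)] a sporadic knot of Table {\rm\ref{table}}.
\end{enumerate}
\end{theorem}

\begin{proof}
A doubly primitive knot that is not standard is sporadic by Lemmas \ref{lem:case1}, \ref{lem:case2} and \ref{lem:case3}.

Conversely, the framed knots of type (I) are doubly primitive by \cite[Theorem 5]{BDH}. Those of type (II) are doubly primitive on the union of two fibers. Those of type (III) read $x^ay^{\pm1}$ and $X^cY^{\pm1}$.

Consider a row of Table \ref{table}. The absorptions and return maps computed in Section \ref{sec:cases} depend only on the weights. They show that the curve is connected, and they give the classes of its $D$-arcs and $E$-arcs. The condition on $b$ says that all $D$-arcs but one have a common height $g$, and that the remaining one has height $g\pm1$. So the curve reads $(xy^g)^lxy^{g\pm1}$ for some $l\geq0$, which is primitive. The condition on $d$ says the same for the $E$-arcs.
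\end{proof}

The duality recalled in the introduction gives the following.

\begin{corollary}\label{cor:dual}
The $(1,1)$-knots with an integral surgery to $L(p,q)$, $p\geq1$, are exactly the surgery duals of the framed knots in Theorem {\rm\ref{thm:main}}. In particular, every simple knot with such a surgery is one of these duals.
\end{corollary}

\begin{corollary}\label{cor:long}
If $L(p,q)$ is not obtained by integral surgery on a linear chain of at most four unknots, then every doubly primitive knot in it is a Berge--Gabai knot.
\end{corollary}

\begin{proof}
A sequence of slopes $D_0,c_1,\dots,c_l,E_0$ on the Heegaard torus, each meeting the next once, presents $L$ as integral surgery on a chain of $l$ unknots. For the rows of Table \ref{table} we can take $(c_1,\dots,c_l)$ to be
\begin{align*}
&(s-jt,\ t,\ s,\ t-\eps ks) &&\text{for S1,}\\
&(s+(j+2)t,\ t,\ s,\ t+(k+2)s) &&\text{for S2,}\\
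&(t+(j-1+\eps)s,\ s,\ t-s) &&\text{for S3,}\\
&(s+(j-1+\eps)t,\ t,\ s) &&\text{for S4.}
\end{align*}
For S5 and for type (III), one slope suffices. Finally, by \cite{Ba}, a lens space that contains a genus one fibered knot is of the form $L(p,1)$, $L(2kl+k+l,2l+1)$ or $L(2kl+k+l+1,2l+1)$. Up to orientation, these are given by the chains with coefficients $(p)$, $(k+1,2,l+1)$ and $(-k,2,l+1)$.
\end{proof}

\begin{remark}
The order of the lens space obtained from a sporadic knot can be read off from the table. Let $z=v_1t+v_2(t+s)+v_3s$, $m=w_2+w_3$ and $m'=w_1+w_2$. After the surgery, the two solid tori have meridians homologous to $b(z)D-mD_0$ and $d(z)E-m'E_0$. Since $D_0\cdot E_0=-\Delta\,(D\cdot E)$, the order is
\[ |\,b(z)d(z)-\Delta mm'\,|. \]
For example, take S1 with $j=2$ and $k=\eps=1$, and let $(b(t),b(s),d(t),d(s))$ be $(2,3,3,4)$ or $(3,5,2,3)$. Or take S3 with $j=2$ and $\eps=-1$, and let it be $(1,2,2,3)$ or $(1,3,1,2)$. In each case $\Delta=1$, so the knot lies in $S^3$. The orders are $22i^2+13i+2$ and $22i^2+9i+1$, with $i=-h-1$ for S1 and $i=m$ for S3. These are the surgery coefficients of the sporadic families in Berge's list (see \cite{Be1, Gr}).
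\end{remark}

\end{document}
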